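\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{The principle of linearized stability for plane flow past an obstacle at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a steady Navier-Stokes flow past an obstacle in the plane, with nonzero velocity at infinity, under either the no-slip condition or the Navier condition with arbitrary friction. Neither smallness nor symmetry is assumed. We prove that the flow is asymptotically stable under small perturbations of finite energy whenever the linearized operator has no unstable or neutral mode. This spectral condition is necessary and sufficient for a global energy estimate for the linearized problem. It yields $L^q$-$L^r$ decay at the rates of the heat equation for $1<q\le2\le r<\infty$, whereas the gradient decays in $L^2$ with the anomalous exponent $3/8$. If there are unstable modes but no neutral ones, the flow has a stable manifold of finite codimension. The main step is a resolvent estimate for the far wake, which in the plane is a scale-critical perturbation of the Oseen operator and may be arbitrarily large.
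\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be an exterior domain with smooth boundary and outward unit normal $\nu$. A viscous incompressible stream past the obstacle $\R^2\setminus\Omega$ is described by
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p,\qquad \dv u=0,\qquad \lim_{|x|\to\infty}u=e_1 .
\end{equation}
The viscosity and the speed at infinity have been scaled to one, so that the Reynolds number is the diameter of the obstacle. On $\partial\Omega$ we impose either the no-slip condition $u=0$ or the Navier condition
\begin{equation}\label{BC}
\nu\cdot u=0,\qquad [(2\mathbb Du)\nu+\alpha u]_{\rm tan}=0,
\end{equation}
where $\mathbb Du$ is the symmetric part of $\nabla u$ and $\alpha$ is any continuous real function.

In practice, the stability of a steady solution $u_*$ is decided by computing eigenvalues of the linearization at $u_*$. This is how one locates the onset of vortex shedding behind a circular cylinder, at a Reynolds number near $46$ \cite{J87}. The \emph{principle of linearized stability} asserts that this procedure is correct: if there is no growing or neutral mode, then small perturbations stay small and die out. In an exterior domain the assertion is delicate, because the essential spectrum always touches the imaginary axis.

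For bounded domains the principle is classical \cite{Sat70,Y89}. For flow past a body in three dimensions it is due to Sazonov \cite{Sa94}; see also \cite{DN10,N16}, the paper \cite{Sa10} on $\R^n$ with $n>2$, and the survey in \cite{GN20}. Stability proofs of this kind rest on decay estimates for the Oseen semigroup, which is generated by the linearization at the constant flow. Such estimates were obtained in three dimensions by Kobayashi and Shibata \cite{KS98} for the no-slip condition. Hishida \cite{H26}, whose paper is our starting point, extended them to the Navier condition when $\alpha\ge0$ and $\alpha+e_1\cdot\nu/2\ge0$. He treated the plane Oseen semigroup with the no-slip condition in \cite{H16}.

Much less is known about plane steady flows. At small Reynolds number they were constructed by Finn and Smith \cite{FS67}, and they are unique by Korobkov and Ren \cite{KR21}. Their stability remained open for half a century, until Maekawa \cite{M21} proved it for small Reynolds number and small, well-localized perturbations. At general Reynolds number, unstable spectrum implies nonlinear instability \cite{FPS06}, and Galdi \cite{G16} gave spectral conditions for time-periodic bifurcation. To our knowledge, the stability half of the principle has been open in the plane.

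The obstruction is the wake. Far downstream,
\[
u_*(x)-e_1\sim m\,x_1^{-1/2}e^{-x_2^2/(4x_1)}e_1 ,
\]
where $|m|$ is proportional to the drag. The velocity deficit times the width of the wake, which is its local Reynolds number, has size $|m|$ at every distance from the body. Thus, unless the drag is small, the linearization does not become a small perturbation of the Oseen operator near infinity. In three dimensions the corresponding number tends to zero.

In this paper we prove the principle for every plane steady flow, whatever its drag (Theorem \ref{thm-nonlin}). We also show that the spectral condition is equivalent to a global energy estimate (Theorem \ref{thm-lin}), and we find the rates of decay of the linearized semigroup (Theorem \ref{thm-decay}). No relation between the friction and the velocity at infinity is imposed; the spectral condition takes its place.

The proof rests on the following observation. The wake feeds energy into a perturbation $w$ essentially only through the transverse component $w_2$. For a perturbation of temporal frequency $\lambda$, incompressibility gives $\partial_2w_2=-\partial_1w_1\approx\lambda w_1$. This limits the rate of amplification along the wake to $C|\lambda|x_1^{-1/2}$, and viscosity prevails once $x_1\gg|\lambda|^{-2}$. The integral of the rate up to that distance is bounded independently of $\lambda$. Hence a bounded weight, chosen according to the frequency, absorbs a wake of any amplitude.

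Bounded monotone weights are familiar from Alinhac's work on wave equations \cite{Al01}, and the better behavior of the transverse component is classical in the steady theory \cite{FS67,G11}. Once the wake is under control, we use a compactness argument of the type found in the limiting absorption principle \cite{Ag75}, pass to space-time estimates as in Kato's theory of smooth perturbations \cite{K66}, and conclude by the Lyapunov-Perron method.

Section \ref{results} states the theorems and section \ref{prep} collects the tools. The wake is treated in section \ref{wake} and the exterior resolvent problem in section \ref{ext}. The three theorems are proved in sections \ref{pf-lin}--\ref{pf-nonlin}.

\section{Results}\label{results}

We write $\|\cdot\|_q$ and $(\cdot,\cdot)$ for the $L^q$ norm and the $L^2$ product over $\Omega$ or $\R^2$, according to where the functions are defined. Lorentz spaces are denoted by $L^{p,q}$. We put $B_R=\{|x|<R\}$ and $\Omega_R=\Omega\cap B_R$. A subscript $\sigma$ on a function space indicates solenoidal fields. Functions are complex valued in the linear theory, and dual spaces consist of antilinear functionals.

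By a \emph{steady flow} we mean a time-independent solution $u_*\in C^1(\overline\Omega)$ of \eqref{NS} and of one of the two boundary conditions, such that $\nabla u_*\in L^2(\Omega)$ and $u_*\to e_1$ uniformly at infinity. Fix one, and set $v=u_*-e_1$. By the theorems of Sazonov \cite{Sa99} and Smith \cite[Theorem 5]{Sm65}, see also \cite[Section XII.8]{G11}, we have $v=\mathbb Ec+O(|x|^{-1+\ep})$ for every $\ep>0$. Here $\mathbb E$ is the Oseen fundamental tensor and $c$ is a constant vector. This statement concerns a neighborhood of infinity and does not involve the boundary condition. With the expansion of $\mathbb E$ \cite[Section VII.3]{G11}, it becomes
\begin{equation}\label{far}
v=We_1+O(|x|^{-1+\ep})\quad(|x|\to\infty),\qquad
W(x)=m\,x_1^{-1/2}e^{-x_2^2/(4x_1)}\mathbf 1_{\{x_1>0\}} .
\end{equation}
The real number $m$ is a fixed nonzero multiple of the drag. Under the no-slip condition the drag equals $\|\nabla u_*\|_2^2$, see for instance \cite[Section 4]{KR22}, so that $m\neq0$.

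Let $H=\{w\in L^2(\Omega);\ \dv w=0,\ \nu\cdot w|_{\partial\Omega}=0\}$, and let $P$ be the orthogonal projection onto $H$. Put $V=H\cap H^1_0(\Omega)$ for the no-slip condition and $V=H\cap H^1(\Omega)$ for \eqref{BC}. The linearized operator $L:V\to V^*$ is defined by
\[
\langle Lw,\phi\rangle=\fa(w,\phi):=2(\mathbb Dw,\mathbb D\phi)+\int_{\partial\Omega}\alpha\,w\cdot\overline\phi\,dS+(u_*\cdot\nabla w+w\cdot\nabla u_*,\phi).
\]
On $V$, the difference $2(\mathbb Dw,\mathbb D\phi)-(\nabla w,\nabla\phi)$ is the boundary integral of $w\cdot\overline\phi$ against the signed curvature; compare \cite[Lemma 5.2]{H26}. Integrating by parts in the terms containing $v$, we therefore get
\begin{equation}\label{form}
\fa(w,\phi)=(\nabla w,\nabla\phi)+(\partial_1w,\phi)-(v\otimes w+w\otimes v,\nabla\phi)+\int_{\partial\Omega}\beta\,w\cdot\overline\phi\,dS
\end{equation}
with a bounded real function $\beta$. This form is closed and sectorial, so that $-L$ generates an analytic semigroup $e^{-tL}$ on $H$.

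We measure dissipation by the Hilbert norm
\[
\|w\|_Y^2=\|\nabla w\|_2^2+\|\zeta w\|_2^2,\qquad
\zeta(x)=(1+|x_1|+x_2^2)^{-1/2}+(1+|x|)^{-3/4}.
\]
Note that $|v|\le C\zeta$, $\zeta\in L^{3,\infty}$ and $\zeta\notin L^2$. Let $Y$ be the space of solenoidal fields with $\|w\|_Y<\infty$ that vanish on $\partial\Omega$ in the no-slip case, and are tangent to it in the Navier case. Let $Y^*$ consist of those $h\in V^*$ for which
\[
\|h\|_{Y^*}:=\sup\{|\langle h,\phi\rangle|;\ \phi\in V,\ \|\phi\|_Y\le1\}<\infty .
\]
It contains the functional $\phi\mapsto(F,\nabla\phi)$ for each $F\in L^2(\Omega)$.

We call $\lambda$ an \emph{eigenvalue} if $(\lambda+L)z=0$ for some nonzero $z\in V$. A \emph{zero mode} is a nonzero $z\in Y$ such that $\fa(z,\phi)=0$ for all $\phi\in V$, with $\fa$ given by \eqref{form}. The larger class is appropriate at $\lambda=0$, since steady disturbances usually have infinite energy. Our two spectral conditions are:
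\begin{itemize}
\item[(H)] There is no zero mode and no eigenvalue on the imaginary axis.
\item[(S)] Condition (H) holds, and there is no eigenvalue with $\re\lambda>0$.
\end{itemize}

\begin{theorem}\label{thm-lin}
Let $u_*$ be any steady flow. Condition {\rm(S)} holds if and only if there is a constant $C$ such that
\begin{equation}\label{energy}
\sup_{0\le t\le T}\|w(t)\|_2^2+\int_0^T\|w\|_Y^2\,dt\le C\Big(\|w(0)\|_2^2+\int_0^T\|h\|_{Y^*}^2\,dt\Big)
\end{equation}
for all $T>0$, all $h\in L^2(0,T;Y^*)$ and all solutions $w\in C([0,T];H)\cap L^2(0,T;V)$ of $\partial_tw+Lw=h$.
\end{theorem}

\begin{theorem}\label{thm-decay}
{\rm(i)} Assume {\rm(H)}. Then there are only finitely many eigenvalues with $\re\lambda>0$, and the associated spectral projection $\Pi$ has finite rank. Put $Q=1-\Pi$, so that $Q=1$ under {\rm(S)}. For $1<q\le2\le r<\infty$,
\begin{equation}\label{LqLr}
\|e^{-tL}QPf\|_r\le Ct^{-(\frac1q-\frac1r)}\|f\|_q\qquad(t>0,\ f\in L^q(\Omega)\cap L^2(\Omega)).
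\end{equation}
{\rm(ii)} Assume {\rm(S)}. For every $\ep>0$,
\begin{equation}\label{grad}
\|\nabla e^{-tL}f\|_2\le C_\ep t^{-\frac38+\ep}\|f\|_2\qquad(t\ge1,\ f\in H).
\end{equation}
If $m\ne0$, then $\limsup_{t\to\infty}t^{3/8}\|\nabla e^{-tL}\|_{H\to L^2}>0$.
\end{theorem}

We turn to the nonlinear problem, in which all fields are real. The perturbation $w=u-u_*$ obeys
\begin{equation}\label{pert}
\partial_tw+Lw=\cN(w),\qquad w(0)=f,\qquad \langle\cN(w),\phi\rangle=(w\otimes w,\nabla\phi).
\end{equation}
For each $f\in H$, the classical two-dimensional theory \cite[Chapter III]{T77} gives a unique solution $w\in C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$. Our main result describes its behavior for large time.

\begin{theorem}\label{thm-nonlin}
Let $u_*$ be any steady flow.

{\rm(i)} If {\rm(S)} holds, there are $\ep_0,C>0$ such that $\|f\|_2<\ep_0$ implies
\begin{equation}\label{stab}
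\sup_{t\ge0}\|w(t)\|_2^2+\int_0^\infty\|w\|_Y^2\,dt\le C\|f\|_2^2,\qquad\lim_{t\to\infty}\|w(t)\|_2=0 .
\end{equation}
If moreover $f\in L^q(\Omega)$ with $1<q<2$, then $\|w(t)\|_2=O(t^{-(1/q-1/2)})$.

{\rm(ii)} If {\rm(H)} holds, there are $\ep_0,\ep_1>0$ and a real analytic map
\[
\Psi:\{g\in QH;\ \|g\|_2<\ep_0\}\to\Pi H,\qquad\|\Psi(g)\|_2\le C\|g\|_2^2,
\]
such that \eqref{stab} holds whenever $f=g+\Psi(g)$. Every solution with $\sup_t\|w(t)\|_2\le\ep_1$ has an initial value of this form.

{\rm(iii)} If there is an eigenvalue with $\re\lambda>0$, then there is $\ep_1>0$ such that $\sup_t\|w(t)\|_2>\ep_1$ for some initial values that are arbitrarily small in $V$.
\end{theorem}

\begin{remark}
Part (iii) is known for the no-slip condition \cite{FPS06} and is included for completeness. Parts (i) and (iii) decide stability unless there is a neutral mode and no growing one. In that case the spectrum does not decide the question even for ordinary differential equations.
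\end{remark}

\begin{remark}
The theorems apply to whichever steady flows exist. Existence under the no-slip condition at every Reynolds number is an open problem \cite{KR22}, which we do not address. Nor do we verify (S) for a specific flow at large Reynolds number. Remark \ref{rem-small} shows that the Finn-Smith flows satisfy it.
\end{remark}

\begin{remark}
By Theorem \ref{thm-decay}(ii), the parabolic rate $t^{-1/2}$ for the gradient fails as soon as the drag is nonzero, however small it is. The reason is that a broad eddy passing the obstacle displaces the thin wake sideways. For the question of optimal gradient decay of the three-dimensional Oseen semigroup, see \cite[Remark 2.2]{H26}.
\end{remark}

\section{Preparatory results}\label{prep}

\subsection{The linearized operator}

We have $(\partial_1w,\phi)+(w,\partial_1\phi)=\int_{\partial\Omega}\nu_1w\cdot\overline\phi\,dS$. Together with \eqref{form} and the trace inequality, this gives, for $w,\phi\in V$,
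\begin{gather}
|\fa(w,\phi)|+|\fa(\phi,w)|\le C\|w\|_Y\|\phi\|_V,\qquad|\re\fa(w,w)|\le C\|w\|_Y^2,\label{a1}\\
\big|\fa(w,w)-\|\nabla w\|_2^2\big|\le C\|w\|_2\|w\|_V .\label{a2}
\end{gather}
The bound for $\fa(w,\phi)$ holds for $w\in Y$ as well. By \eqref{a2} we can fix $\Lambda\ge1$ such that
\begin{equation}\label{high}
|\lambda|\|w\|_2^2+\|w\|_V^2\le C|\langle(\lambda+L)w,w\rangle|\qquad(\re\lambda\ge0,\ |\lambda|\ge\Lambda).
\end{equation}

For $\re\lambda>0$ the form $\lambda(w,\phi)+(\nabla w,\nabla\phi)+(\partial_1w,\phi)-\frac12\int_{\partial\Omega}\nu_1w\cdot\overline\phi\,dS$ is coercive on $V$. The remaining part of $\lambda+L$ is compact from $V$ to $V^*$, since $v$ vanishes at infinity. By the analytic Fredholm theorem, $(\lambda+L)^{-1}:V^*\to V$ is meromorphic in $\re\lambda>0$. Its poles are the eigenvalues; they have finite multiplicity and lie in
\[
\Sigma=\{\lambda\in\mathbb C;\ \re\lambda>0,\ |\lambda|\le\Lambda\}.
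\]
If $\mu>0$ and no eigenvalue has real part $\mu$, we denote by $\Pi_\mu$ the spectral projection for the eigenvalues with $\re\lambda>\mu$. It has finite rank, is bounded from $V^*$ to $V$, and preserves real fields.

\subsection{Extension and cut-off}

Fix $R_0\ge1$ with $\R^2\setminus\Omega\subset B_{R_0/2}$, and put $D=B_{R_0}$. A field $w\in Y$ has no flux through any component of $\partial\Omega$. Hence $w=\nabla^\perp\psi$ in $\Omega\cap D$ for some $\psi\in H^2(\Omega\cap D)$ of mean zero. Extending $\psi$ to $H^2(D)$, we obtain a linear solenoidal extension $Ew$ of $w$ to $\R^2$ with
\[
\|Ew\|_{H^1(D)}\le C\|w\|_{H^1(\Omega\cap D)} .
\]
In the other direction, write $\phi\in H^1_\sigma(\R^2)$ as $\nabla^\perp\psi$ with $\int_D\psi=0$. Put $J\phi=\nabla^\perp(\chi\psi)$, where $1-\chi\in C_0^\infty(D)$ and $\chi=0$ on $B_{R_0/2}$. Then $J\phi\in V$, $J\phi=\phi$ outside $D$, and $\|J\phi\|_{H^j(D)}\le C\|\phi\|_{H^j(D)}$ for $j=0,1$.

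If $w\in V$ and $\phi_n\in C^\infty_{0,\sigma}(\R^2)$ tends to $Ew$ in $H^1$, then $w+J(\phi_n-Ew)\to w$. So fields of bounded support are dense in $V$. We also note that the Gagliardo-Nirenberg inequalities for $\chi w$ and $(1-\chi)w$ give
\begin{equation}\label{GN}
\|w\|_p\le C\|w\|_2^{2/p}\|w\|_Y^{1-2/p}\qquad(2\le p<\infty,\ w\in V).
\end{equation}

\subsection{Sobolev spaces adapted to the Oseen operator}

For $\lambda\in\Sigma\cup\{0\}$ put $\tau=\operatorname{Im}\lambda$ and
\[
O_\lambda=\lambda+\partial_1-\Delta,\qquad d_\lambda(\xi)=\lambda+i\xi_1+|\xi|^2,\qquad
\|g\|_{(s)}=\big\||d_\lambda|^{s/2}\widehat g\,\big\|_2 ,
\]
where $\widehat g$ is the unitary Fourier transform on $\R^2$. These norms depend on $\lambda$, but \emph{all constants below are independent of $\lambda$}. For $\lambda\in\Sigma$, let $Z^s$ be $H^s_\sigma(\R^2)$ with the norm $\|\cdot\|_{(s)}$. We identify its dual with $Z^{-s}$. The operator $O_\lambda$ is an isometry from $Z^s$ onto $Z^{s-2}$.

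The modulus $|d_\lambda|$ is comparable to $\re\lambda+|\tau+\xi_1|+|\xi|^2$. Distinguishing the cases $|\xi_1|\ge|\tau|/2$ and $|\xi_1|<|\tau|/2$, we find
\begin{equation}\label{dlow}
|d_\lambda(\xi)|\ge c(\re\lambda+\tau^2)\ge c'|\lambda|^2 .
\end{equation}
Clearly $\|\nabla g\|_{(s-1)}\le\|g\|_{(s)}$ and $\|g\|_{(1)}\le C\|g\|_{H^1}$. Let $\rho(x)=(|x_1|+x_2^2)^{1/2}$.

\begin{lemma}\label{hardy}
Let $0\le s<3/2$ and $1/p=1/2-s/3$. Then
\[
\|g\|_p+\|\rho^{-s}g\|_2\le C\|g\|_{(s)},\qquad\|\zeta g\|_2\le C\|g\|_{(1)} .
\]
In particular, $\|g\|_{H^1(B_R)}\le C_R\|g\|_{(s)}$ if $1\le s<3/2$.
\end{lemma}

\begin{proof}
Let $s>0$. The set $\{\rho<r\}$ has measure $cr^3$, so $\rho^{-s}\in L^{3/s,\infty}$. Since $|d_\lambda(\xi)|\ge c\rho(\xi+\tau e_1)^2$, H\"older's inequality in Lorentz spaces gives $\|\widehat g\|_{L^{p',2}}\le C\|g\|_{(s)}$. By the Hausdorff-Young inequality, $\|g\|_{L^{p,2}}\le C\|g\|_{(s)}$. Now use $L^{p,2}\subset L^p$ and H\"older's inequality again. For the last assertion, apply the result also to $\nabla g$ with index $s-1$.
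\end{proof}

The next lemma expresses the smallness of the transverse component in the wake. Given $\lambda\in\Sigma$, $R\ge1$ and $X>0$, put $\ell=|\lambda|$ and
\[
\eta(y)=y^{-1/2}\mathbf 1_{\{R<y<X\}},\quad k(y)=\ell e^{-\ell y}\mathbf 1_{\{y>0\}},\quad
a(x_1)=\ell\eta(x_1)+\ell\int k(y)\eta(x_1+y)\,dy .
\]
Then $a=0$ on $[X,\infty)$. Since $\int k=1$,
\begin{equation}\label{a-bounds}
\|a\|_{L^\infty(\R)}\le2\ell R^{-1/2},\qquad\|a\|_{L^1(\R)}\le4\ell X^{1/2},\qquad\|a\|_{L^{3/2}(\R)}\le C\ell X^{1/6}.
\end{equation}

\begin{lemma}\label{trans}
Let $M(x_1)\ge0$ be bounded and nonincreasing. For $w\in Z^1$,
\begin{align}
\int_{R<x_1<X}M\frac{|w_2|^2}{\rho^2}\,dx&\le C\int aM|w|^2\,dx+CR^{-1/4}\|M\|_\infty\|w\|_{(1)}^2,\label{t1}\\
\int_{R<x_1<X}\frac{|w_2|^2}{\rho^2}\,dx&\le C\big((\ell^2X)^{1/6}+R^{-1/4}\big)\|w\|_{(1)}^2,\label{t2}
\end{align}
where $C$ does not depend on $R$, $X$ or $M$.
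\end{lemma}

\begin{proof}
Split $w=w^\flat+w^\sharp$, where $w^\flat(x)=\int k(y)e^{-i\tau y}w(x-ye_1)\,dy$. With $\kappa=\tau+\xi_1$, the two parts are given by the Fourier multipliers $\ell/(\ell+i\kappa)$ and $i\kappa/(\ell+i\kappa)$.

Since $w$ is solenoidal, $|\widehat w_2|=|\xi_1||\widehat w|/|\xi|$. Using $|\xi_1|\le\ell+|\kappa|$, we get
\[
|\xi|\,|\widehat{w^\sharp_2}|^2\le\frac{\kappa^2(\ell+|\kappa|)}{\ell^2+\kappa^2}|\widehat w|^2\le2|\kappa||\widehat w|^2\le2|d_\lambda||\widehat w|^2 .
\]
The embedding $\dot H^{1/2}(\R^2)\subset L^4$ gives $\|w^\sharp_2\|_4\le C\|w\|_{(1)}$. As $\|\rho^{-2}\|_{L^2(x_1>R)}=CR^{-1/4}$, the contribution of $w_2^\sharp$ is bounded by the last term of \eqref{t1}.

For the other part we have $\partial_2w_2^\flat=-\partial_1w_1^\flat=(\ell+i\tau)w_1^\flat-\ell w_1$. Let $e(x_1)=\int|w|^2dx_2$. Jensen's inequality gives $\int|w^\flat|^2dx_2\le k*e$. Hence
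\[
\sup_{x_2}|w_2^\flat|^2\le2\|w_2^\flat\|_{L^2_{x_2}}\|\partial_2w_2^\flat\|_{L^2_{x_2}}\le C\ell\,(e+k*e)(x_1).
\]
Since $\int\rho^{-2}dx_2=\pi x_1^{-1/2}$, the contribution of $w_2^\flat$ is at most
\[
C\ell\int M\eta\,(e+k*e)\,dx_1\le C\int aMe\,dx_1 .
\]
Here we used Fubini's theorem and $M(x_1+y)\le M(x_1)$ for $y>0$. This proves \eqref{t1}.

For \eqref{t2}, take $M=1$. Minkowski's inequality, the embedding $\dot H^{1/3}(\R)\subset L^6(\R)$ applied to $e^{i\tau x_1}w$, and \eqref{dlow} give
\[
\|e\|_{L^3(\R)}\le C\int|\kappa|^{2/3}|\widehat w|^2d\xi\le C\ell^{-2/3}\|w\|_{(1)}^2 .
\]
Now use $\int ae\le\|a\|_{3/2}\|e\|_3$ and \eqref{a-bounds}.
\end{proof}

\section{Wake problem in the whole plane}\label{wake}

Fix a smooth function $\theta$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$, and put $W_R=\theta(x_1/R)W$. Uniformly in $R\ge1$, the function $U=W_R$ satisfies
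\begin{equation}\label{U}
\operatorname{supp}U\subset\{x_1\ge1\},\qquad|U|+\rho|\partial_2U|+\rho^2|\partial_1U|\le C|m|\rho^{-1}.
\end{equation}
For such $U$, regard $\cB_Uw=\dv\big(U(e_1\otimes w+w\otimes e_1)\big)$ as a functional on solenoidal fields:
\begin{equation}\label{B}
\langle\cB_Uw,\phi\rangle=-\int U\big[2w_1\partial_1\overline\phi_1+w_2(\partial_1\overline\phi_2+\partial_2\overline\phi_1)\big]dx .
\end{equation}
Under \eqref{U} we have
\begin{equation}\label{Bbound}
\|\cB_Uw\|_{(s-2)}\le C\|w\|_{(s)}\qquad(0\le s<3/2).
\end{equation}
Indeed, for $s\le1$ the pairing \eqref{B} is bounded by $C\|\rho^{-s}w\|_2\|\rho^{s-1}\nabla\phi\|_2$. For $s\ge1$, an integration by parts bounds it by $C(\|\rho^{1-s}\nabla w\|_2+\|\rho^{-s}w\|_2)\|\rho^{s-2}\phi\|_2$. In both cases Lemma \ref{hardy} gives $C\|w\|_{(s)}\|\phi\|_{(2-s)}$.

The constant obtained in \eqref{Bbound} is proportional to $|m|$ and does not improve as $R\to\infty$. Nevertheless the following holds.

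\begin{proposition}\label{prop-wake}
Let $m\in\R$ and $1/2<s\le1$. For every sufficiently large $R$, the operator $\cL_\lambda=O_\lambda+\cB_{W_R}:Z^1\to Z^{-1}$ is bijective for all $\lambda\in\Sigma$, and
\begin{equation}\label{wake-est}
\|w\|_{(s)}\le C\|\cL_\lambda w\|_{(s-2)},\qquad\|w\|_{(s)}\le C\|\cL_\lambda^*w\|_{(s-2)}\qquad(w\in Z^1).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a weighted energy estimate.}
Suppose that $w\in Z^1$ and $\cL_\lambda w=\dv F$ with $F\in L^2$. We claim that
\begin{equation}\label{claim}
\|w\|_{(1)}\le C\|F\|_2
\end{equation}
if $R$ is large. Put $G=W_R(e_1\otimes w+w\otimes e_1)$, so that $\|G\|_2\le C\|w\|_{(1)}$. Then
\begin{equation}\label{eq-plane}
O_\lambda w+\nabla p=\dv(F-G),\qquad p=\Delta^{-1}\dv\dv(F-G)\in L^2 .
\end{equation}
Taking Fourier transforms, we get
\[
\|w\|_{(1)}^2=\int|d_\lambda\widehat w||\widehat w|\,d\xi\le\big(\|F\|_2+C\|w\|_{(1)}\big)\|\nabla w\|_2 .
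\]
Since $\|\nabla w\|_2\le\|w\|_{(1)}$, it follows that
\begin{equation}\label{N}
\|w\|_{(1)}+\|\rho^{-1}w\|_2+\ell\|w\|_2+\|p\|_2\le CN,\qquad N:=\|\nabla w\|_2+\|F\|_2 .
\end{equation}
So it suffices to estimate $\nabla w$.

Let $A,K\ge1$ be constants to be chosen. Take $a$ as in Lemma \ref{trans} with $X=K^2\ell^{-2}$, and define
\[
M(x_1)=\exp\Big(A\int_{x_1}^\infty a(y)\,dy\Big).
\]
Then $M=1$ on $[X,\infty)$, and \eqref{a-bounds} gives
\[
1\le M\le M_*:=e^{4AK},\qquad0\le-M'=AaM\le2A\Lambda M_*R^{-1/2}.
\]
The essential point is that $M_*$ is independent of $\lambda$ and $R$.

Test \eqref{eq-plane} with $Mw$ and take the real part. The transport term gives $\frac12\int|M'||w|^2$. All other terms containing $M'$, including the pressure term, are bounded by $CN\|M'w\|_2$ in view of \eqref{N}. Thus
\begin{equation}\label{weighted}
\int M|\nabla w|^2+\frac12\int|M'||w|^2\le CN\|M'w\|_2+M_*\|F\|_2\|\nabla w\|_2+I_1+I_2,
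\end{equation}
where
\[
I_1=\int MW_R\,\partial_1|w_1|^2,\qquad I_2=\re\int MW_R\,w_2(\partial_1\overline w_2+\partial_2\overline w_1).
\]
Integrate by parts in $I_1$. Since $|\partial_1W_R|\le CR^{-1/2}\rho^{-2}$,
\[
|I_1|\le CN\|M'w\|_2+CM_*R^{-1/2}N^2 .
\]
Next,
\[
|I_2|\le\frac12\int M|\nabla w|^2+C\int_{x_1>R}M\rho^{-2}|w_2|^2 .
\]
The part of the last integral over $x_1\ge X$ is at most $K^{-2}\ell^2\|w\|_2^2\le CK^{-2}N^2$, because $M=1$ there. We apply \eqref{t1} to the other part and obtain
\[
|I_2|\le\frac12\int M|\nabla w|^2+C_1\int aM|w|^2+C\big(K^{-2}+M_*R^{-1/4}\big)N^2 .
\]
The constants $C$ and $C_1$ so far depend only on $\Lambda$ and on an upper bound for $|m|$.

Fix $A\ge4C_1$, so that $C_1aM\le|M'|/4$. Moreover,
\[
CN\|M'w\|_2\le\frac14\int|M'||w|^2+C^2\|M'\|_\infty N^2 .
\]
Hence \eqref{weighted} reduces to
\[
\frac12\|\nabla w\|_2^2\le M_*\|F\|_2\|\nabla w\|_2+C\big(K^{-2}+M_*R^{-1/4}\big)\big(\|\nabla w\|_2+\|F\|_2\big)^2,
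\]
with $C$ independent of $K$ and $R$. Choosing first $K$ and then $R$ large, we get $\|\nabla w\|_2\le C\|F\|_2$. This proves \eqref{claim}.

\emph{Step 2: the case $s=1$.}
Let $\cL_\lambda w=f$ and $w^0=O_\lambda^{-1}f$. Then $\cL_\lambda(w-w^0)=-\cB_{W_R}w^0=\dv F$ with $\|F\|_2\le C\|w^0\|_{(1)}=C\|f\|_{(-1)}$. So \eqref{claim} gives the first inequality in \eqref{wake-est}. It holds uniformly when $m$ is replaced by $tm$ with $0\le t\le1$. By the method of continuity, $\cL_\lambda$ is bijective. The second inequality follows by duality.

\emph{Step 3: the case $1/2<s<1$.}
For $\ep>0$ let now $X=\max\{R,\ep\ell^{-2}\}$. Split $\cB_{W_R}=\cB'+\cB''$, where $\cB'=\cB_U$ with $U=W_R-W_X$, and $\cB''=\cB_{W_X}$. The function $U$ satisfies \eqref{U} and vanishes outside $R<x_1<2\ep\ell^{-2}$. Since $\partial_1\phi_1=-\partial_2\phi_2$, the first term of \eqref{B} equals $-2\int\partial_2(Uw_1)\overline\phi_2$. Thus every term contains an undifferentiated factor $w_2$ or $\phi_2$, and \eqref{t2} and Lemma \ref{hardy} yield
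\[
\|\cB'\|_{Z^1\to Z^{-1}}\le C(\ep^{1/12}+R^{-1/8}).
\]
On the Fourier side the spaces $Z^t$ are weighted $L^2$ spaces, so we may interpolate this bound with \eqref{Bbound}. For $\ep$ small and $R$ large we obtain
\[
\|\cB'\|_{Z^t\to Z^{t-2}}\le\tfrac12\qquad\text{for }t=s,\ 1,\ 2-s .
\]
By duality the same holds for $(\cB')^*$.

On the support of $W_X$ we have $\rho^{-1}\le C_\ep\ell^{1-s}\rho^{-s}$. Using \eqref{B} for $\cB''$, and its form after integration by parts for the adjoint, we get
\begin{equation}\label{tail}
\|\cB''w\|_{(-1)}+\|(\cB'')^*w\|_{(-1)}\le C\|\rho^{-1}w\|_{L^2(x_1>X)}\le C\ell^{1-s}\|w\|_{(s)} .
\end{equation}
Given $f=\cL_\lambda w$, solve $(O_\lambda+\cB')w^1=f$ in $Z^1$ by a Neumann series. Then $\|w^1\|_{(s)}\le2\|f\|_{(s-2)}$ and $\cL_\lambda(w-w^1)=-\cB''w^1$. By \eqref{dlow}, Step 2 and \eqref{tail},
\[
\|w-w^1\|_{(s)}\le C\ell^{s-1}\|w-w^1\|_{(1)}\le C\|w^1\|_{(s)} .
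\]
This is the first inequality in \eqref{wake-est}. The second is obtained by replacing each operator with its adjoint.
\end{proof}

\section{Resolvent in exterior domains}\label{ext}

For $\lambda\in\Sigma\cup\{0\}$, $w\in V$ and $h\in V^*$, set
\[
|w|_\lambda=\|Ew\|_{(1)},\qquad[h]_\lambda=\sup\{|\langle h,\phi\rangle|;\ \phi\in V,\ |\phi|_\lambda\le1\}.
\]
Lemma \ref{hardy} and \eqref{dlow} give
\begin{equation}\label{norms}
\|w\|_Y+|\lambda|\|w\|_2\le C|w|_\lambda\le C'\|w\|_V,\qquad[h]_\lambda\le C\|h\|_{Y^*},\qquad|J\phi|_\lambda\le C\|\phi\|_{(1)} .
\end{equation}
For the last inequality, note that $EJ\phi-\phi$ vanishes outside $D$ and has $H^1$ norm at most $C\|\phi\|_{H^1(D)}$.

We call $w\in V$ and $w'\in H^1_\sigma(\R^2)$ \emph{associated} if $w'=Ew$ or $w=Jw'$. Let $(w,w')$ and $(\phi,\phi')$ be associated pairs, and let $U=W_R$ or $U=0$. Comparing \eqref{form} with \eqref{B}, inside and outside $D$, we obtain
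\begin{equation}\label{compare}
\begin{split}
&\big|\langle(\lambda+L)w,\phi\rangle-\langle(O_\lambda+\cB_U)w',\phi'\rangle\big|\\
&\qquad\le C\|w'\|_{H^1(D)}\|\phi'\|_{H^1(D)}+2\int_{\R^2\setminus D}|v-Ue_1||w'||\nabla\phi'|\,dx .
\end{split}
\end{equation}
By \eqref{far}, the remainder $v_R=v-W_Re_1$ belongs to $L^p(\Omega)$ for all $2<p\le\infty$. From now on, elements of $L^2(\Omega)$ are extended by zero when a norm over $\R^2$ is applied to them.

The following lemma requires no spectral assumption.

\begin{lemma}\label{apriori}
There is $R_1$ such that, for $\lambda\in\Sigma$ and $w\in V$,
\begin{equation}\label{ap1}
|w|_\lambda\le C\big([(\lambda+L)w]_\lambda+\|w\|_{L^2(\Omega_{2R_1})}\big).
\end{equation}
If $1/2<s<1$ and $(\lambda+L)w=Pf$ with $f\in L^2(\Omega)$, then
\begin{equation}\label{ap2}
\|Ew\|_{(s)}\le C\big(\|f\|_{(s-2)}+\|f\|_{H^{-1}(\R^2)}+|w|_\lambda\big).
\end{equation}
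Both statements also hold for $\overline\lambda+L^*$ in place of $\lambda+L$.
\end{lemma}

\begin{proof}
Put $h=(\lambda+L)w$, and fix $R$ as in Proposition \ref{prop-wake} with index $1$. Apply \eqref{compare} with $U=W_R$ to the pairs $(w,Ew)$ and $(J\phi',\phi')$, where $\|\phi'\|_{(1)}\le1$. By \eqref{wake-est} we get, for any $R_1>R_0$,
\[
|w|_\lambda\le C[h]_\lambda+C_{R_1}\|w\|_{H^1(\Omega_{R_1})}+C\|v_R\|_{L^3(|x|>R_1)}\|w\|_6 .
\]
Since $\|w\|_6\le C|w|_\lambda$, the last term is absorbed if $R_1$ is large.

To lower the order of the local term, take $0\le\chi_1\in C_0^\infty(B_{2R_1})$ with $\chi_1=1$ on $B_{R_1}$. Let $\psi$ be the stream function of $w$ with mean zero on the annulus $R_1<|x|<2R_1$. Then $\phi=\chi_1w+\psi\nabla^\perp\chi_1$ belongs to $V$, and
\[
\|\phi\|_2+\|\nabla\phi-\chi_1\nabla w\|_2\le C\|w\|_{L^2(\Omega_{2R_1})},\qquad\|\phi\|_V\le C|w|_\lambda .
\]
Testing the equation with $\phi$ and using the trace inequality, we find
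\[
\int_\Omega\chi_1|\nabla w|^2\le C|w|_\lambda\big([h]_\lambda+\|w\|_{L^2(\Omega_{2R_1})}\big).
\]
Young's inequality now gives \eqref{ap1}.

For \eqref{ap2}, fix $R$ as in Proposition \ref{prop-wake} with index $s$. Use the same pairs, now with $\|\phi'\|_{(2-s)}\le1$. Since $2-s<3/2$, Lemma \ref{hardy} gives $\|\phi'\|_{H^1(D)}\le C$. Hence
\[
|(f,J\phi')|\le|(f,\phi')|+|(f,J\phi'-\phi')|\le\|f\|_{(s-2)}+C\|f\|_{H^{-1}(\R^2)} .
\]
Let $p=3/(2-s)$, which exceeds $2$. By H\"older's inequality and Lemma \ref{hardy},
\[
\int_\Omega|v_R|\big(|w||\nabla\phi'|+|\nabla w||\phi'|\big)\le C\|v_R\|_p\,|w|_\lambda .
\]
Thus \eqref{compare} bounds $\|\cL_\lambda Ew\|_{(s-2)}$ by the right side of \eqref{ap2}, and \eqref{wake-est} applies.

For the adjoint, exchange the two pairs in \eqref{compare} and use the second inequality in \eqref{wake-est}. The remainder is then $\int|v_R||\phi'||\nabla w|$. It has just been estimated for \eqref{ap2}, and for \eqref{ap1} one uses $\|\phi'\|_6\le C$. The local estimate is unchanged.
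\end{proof}

\begin{proposition}\label{prop-res}
Assume {\rm(H)}. There is $\delta\in(0,1)$ such that the strip $0<\re\lambda\le\delta$ contains no eigenvalue, and
\begin{equation}\label{res}
|(\lambda+L)^{-1}h|_\lambda+|(\overline\lambda+L^*)^{-1}h|_\lambda\le C[h]_\lambda\qquad(\lambda\in\Sigma,\ \re\lambda\le\delta).
\end{equation}
In particular, only finitely many eigenvalues have positive real part, and $\Pi=\Pi_\delta$.
\end{proposition}

\begin{proof}
By the Fredholm property and duality, it suffices to prove $|w|_\lambda\le C[(\lambda+L)w]_\lambda$ for small $\re\lambda$. Suppose that this fails. Then there are $\lambda_n\in\Sigma$ and $w_n\in V$ with
\[
\lambda_n\to i\tau\in i\R,\qquad|w_n|_{\lambda_n}=1,\qquad[(\lambda_n+L)w_n]_{\lambda_n}\to0 .
\]
By \eqref{norms}, a subsequence converges to some $z$ weakly in $Y$ and strongly in $L^2(\Omega_{2R_1})$. By \eqref{ap1}, $z\ne0$. In the limit, $i\tau(z,\phi)+\fa(z,\phi)=0$ for all $\phi\in V$ of bounded support.

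If $\tau=0$, this identity extends to all $\phi\in V$ by \eqref{a1}, so that $z$ is a zero mode. If $\tau\ne0$, then \eqref{norms} also gives $z\in L^2$, so that $i\tau$ is an eigenvalue. Both cases contradict (H).
\end{proof}

\section{Proof of Theorem \ref{thm-lin}}\label{pf-lin}

We abbreviate $L^2(0,\infty;Y)$ to $L^2Y$, and similarly for other spaces. Under (H), define
\begin{equation}\label{green}
(\cG h)(t)=\int_0^te^{-(t-t')L}Qh(t')\,dt'-\int_t^\infty e^{(t'-t)L}\Pi h(t')\,dt' .
\end{equation}
The first integral stands for the variational solution with force $Qh$ and zero initial value. The second is taken in the finite-dimensional range of $\Pi$.

\begin{proposition}\label{prop-time}
Assume {\rm(H)}. For $g\in QH$ and $0\le\mu\le\delta$,
\begin{gather}
\|e^{-\mu t}\cG h\|_{L^2Y}\le C\|e^{-\mu t}h\|_{L^2Y^*},\qquad\|\cG h\|_{L^\infty H}\le C\|h\|_{L^2Y^*},\label{G1}\\
\|e^{-tL}g\|_{L^\infty H}+\|e^{-tL}g\|_{L^2Y}\le C\|g\|_2,\label{G2}
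\end{gather}
with $C$ independent of $\mu$.
\end{proposition}

\begin{proof}
We have $\|e^{tL}\Pi\|_{V^*\to V}\le Ce^{-\delta't}$ for $t\ge0$ and some $\delta'>\delta$. So Young's inequality handles the second integral in \eqref{green}. Denote the first one by $w$.

The function $(\lambda+L)^{-1}Q:Y^*\to Y$ is holomorphic in $\re\lambda>0$, and we claim that it is bounded there. For $|\lambda|\ge\Lambda$ this follows from \eqref{high}. For $\lambda\in\Sigma$ with $\re\lambda\le\delta$ it follows from \eqref{res} and \eqref{norms}, since $(\lambda+L)^{-1}\Pi$ is bounded there. The remaining $\lambda$ lie in a compact subset of the half-plane. The Paley-Wiener theorem for Hilbert spaces, applied to the Laplace transform of $w$, now gives the first estimate in \eqref{G1}.

The range of $\Pi$ is contained in $LV$, which lies in $Y^*$ by \eqref{a1}. Hence $Q$ is bounded on $Y^*$. The energy identity and \eqref{a1} give
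\[
\|w(t)\|_2^2\le C\int_0^t\big(\|w\|_Y^2+\|Qh\|_{Y^*}\|w\|_Y\big)dt'\le C\|h\|^2_{L^2Y^*},
\]
which completes \eqref{G1}. The same arguments apply to $L^*$ and $Q^*$.

Let $\phi$ solve $\partial_t\phi+L^*\phi=Q^*h(T-t)$ with $\phi(0)=0$. Then
\[
\Big|\int_0^T\langle h(t),e^{-tL}g\rangle\,dt\Big|=|(\phi(T),g)|\le C\|h\|_{L^2Y^*}\|g\|_2 .
\]
By duality this bounds the second term in \eqref{G2}. The first is then bounded by the energy identity and \eqref{a1}.
\end{proof}

Under (S) we have $\Pi=0$, and Proposition \ref{prop-time} gives \eqref{energy}.

Conversely, assume \eqref{energy}. Apply it to $e^{\lambda t}w$ with $w\in V$ and $\re\lambda\ge0$, divide by $\int_0^T|e^{\lambda t}|^2dt$, and let $T\to\infty$. This gives
\begin{equation}\label{nec}
\|w\|_Y\le C\|(\lambda+L)w\|_{Y^*},
\end{equation}
which excludes eigenvalues with $\re\lambda\ge0$. It remains to exclude a zero mode $z$.

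We first approximate $z$. Take $\lambda=0$ in the definition of $\|\cdot\|_{(1)}$, and let $Z$ be the completion of $C^\infty_{0,\sigma}(\R^2)$ in this norm. Lemma \ref{hardy} applies to its elements, and $O_0$ is an isometry from $Z$ onto its dual. Inequality \eqref{compare} with $\lambda=0$ and $U=0$ is valid for the pair $(z,Ez)$ as well, and shows that
\[
|\langle O_0Ez,\phi'\rangle|\le C\|z\|_Y\|\phi'\|_{(1)}\qquad(\phi'\in C^\infty_{0,\sigma}(\R^2)).
\]
So there is $z'\in Z$ such that $O_0(z'-Ez)$ vanishes on $C^\infty_{0,\sigma}(\R^2)$. The curl of $z'-Ez$ belongs to $L^2$ and is annihilated by $\partial_1-\Delta$, so it is zero. Therefore $z'-Ez$ is harmonic with gradient in $L^2$, hence constant. The constant vanishes since $\zeta\notin L^2$. Thus $Ez\in Z$.

Choose $z_n'\in C^\infty_{0,\sigma}(\R^2)$ tending to $Ez$ in $Z$, and put $z_n=z+J(z_n'-Ez)$, with $J$ given by the same local formula as before. Then $z_n\in V$ has bounded support, $z_n\to z$ in $Y$, and $(z_n)$ is a Cauchy sequence for $|\cdot|_0$. By \eqref{compare} with $U=0$, we have $|\fa(w,\phi)|\le C|w|_0|\phi|_0$ on $V$. Since $\fa(z_n,\phi)=\lim_j\fa(z_n-z_j,\phi)$, it follows that
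\[
|\fa(z_n,\phi)|\le\ep_n|\phi|_0\quad(\phi\in V),\qquad\ep_n\to0 .
\]

Now let $g\in C_0^\infty(\Omega)$ and $\phi_\mu=(\mu+L^*)^{-1}Pg$ for $0<\mu<1$. By \eqref{nec} and duality, $\phi_\mu$ is bounded in $Y$. Lemma \ref{apriori} then gives $|\phi_\mu|_0\le|\phi_\mu|_\mu\le C$. Consequently
\[
|(z_n,g)|=|\mu(z_n,\phi_\mu)+\fa(z_n,\phi_\mu)|\le\mu|(z_n,\phi_\mu)|+C\ep_n .
\]
Letting $\mu\to0$ and then $n\to\infty$, we get $(z,g)=0$. Hence $z=0$, and Theorem \ref{thm-lin} is proved.\qed

\begin{remark}\label{rem-small}
Here is an example in which (S) can be checked. Let the obstacle be $\ep\mathcal K$, where $\mathcal K$ is a fixed body with the origin in its interior, and impose the no-slip condition. Put $\gamma=1/|\log\ep|$. For small $\ep$, the flow of \cite{FS67} (see also \cite{KR21}) satisfies
\[
|v|\le C\gamma\log\frac2{|x|}\quad(|x|\le1),\qquad|x|^{1/2}|v_1|+|x|^{3/4}|v_2|\le C\gamma\quad(|x|\ge1).
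\]
Here and in the rest of the remark, $C$ is independent of $\ep$.

Cut off the stream function of $v$ and the pressure in $1/2<|x|<1$. This gives a solution $\tilde v$ of the steady Oseen system in $\R^2$ with force $g-\dv(\tilde v\otimes\tilde v)$, where $g$ is supported in that annulus and $|g|\le C\gamma$ by interior regularity. Since $\mathbb E\in L^{3,\infty}$, $\nabla\mathbb E\in L^{3/2,\infty}$ and $\partial_1\mathbb E\in L^{12/11}$,
\[
\|\tilde v\|_{L^{3,\infty}}\le C\big(\gamma+\|\tilde v_1^2\|_{12/5}+\|\tilde v_2\|_3\|\tilde v\|_{L^{3,\infty}}\big).
\]
The left side is finite by \eqref{far}. Hence $\|v\|_{L^{3,\infty}}\le C\gamma$.

As $|v|\le C$, we can fix $\Lambda$, $R_0=1$ and $J$ independently of $\ep$, and let $E$ be the extension by zero. Let $\lambda\in\Sigma$ and $h=(\lambda+L)w$. Inequality \eqref{compare} with $U=0$ and the energy identity give
\[
|w|_\lambda\le C\big([h]_\lambda+\|w\|_{H^1(B_1)}+\gamma|w|_\lambda\big),\qquad
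\|\nabla w\|_2^2\le2[h]_\lambda|w|_\lambda+C\gamma^2|w|_\lambda^2 .
\]
Since $w$ vanishes on a disk of radius $c\ep$, we have $\|w\|_{H^1(B_1)}^2\le C\gamma^{-1}\|\nabla w\|_2^2$. For small $\ep$ it follows that $|w|_\lambda\le C\gamma^{-1}[h]_\lambda$ on all of $\Sigma$. The proof of Proposition \ref{prop-time}, with $\Pi=0$, uses nothing more. So \eqref{energy} holds, and (S) follows from Theorem \ref{thm-lin}.
\end{remark}

\section{Proof of Theorem \ref{thm-decay}}\label{pf-decay}

\subsection{Decay of the velocity}

Assume (H). The statement on the eigenvalues is part of Proposition \ref{prop-res}. Let $0<b<1/2$. We prove that
\begin{equation}\label{master}
\|e^{-tL}QPf\|_2\le Ct^{-b}\big\|(t^{-1}+\xi_1^2)^{-b/2}|\xi|^{-b}\widehat f\,\big\|_2\qquad(t\ge1/\delta,\ f\in L^2(\Omega)).
\end{equation}
The proof applies without change to $L^*$ and $Q^*$.

Put $\lambda=t^{-1}+i\tau$ and $w_\lambda=(\lambda+L)^{-1}Pf$. By \eqref{G2}, the norm of $e^{-tL}QPf$ is bounded by a constant times its value at any earlier time. Plancherel's theorem therefore gives
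\begin{equation}\label{planch}
t\|e^{-tL}QPf\|_2^2\le C\int_0^\infty e^{-2t'/t}\|e^{-t'L}QPf\|_2^2\,dt'\le C\int_\R\|w_\lambda\|_2^2\,d\tau .
\end{equation}

For $|\lambda|\ge\Lambda$, combine \eqref{high} with $|(f,w)|\le C\|f\|_{H^{-2b}(\R^2)}\|w\|_2^{1-2b}\|w\|_V^{2b}$. We get $\|w_\lambda\|_2\le C|\lambda|^{b-1}\|f\|_{H^{-2b}}$, which is square integrable in $\tau$.

For $|\lambda|\le\Lambda$, take $s=1-b$. By \eqref{res}, and by treating $|\xi|\le1$ and $|\xi|\ge1$ separately,
\[
|w_\lambda|_\lambda\le C\|f\|_{(-1)}\le C\big(\|f\|_{(s-2)}+\|f\|_{H^{-1}}\big).
\]
Hence \eqref{dlow} and \eqref{ap2} give
\[
\|w_\lambda\|_2^2\le C(t^{-1}+\tau^2)^{b-1}\big(\|f\|_{(-1-b)}^2+\|f\|_{H^{-1}}^2\big).
\]
Since $\int(t^{-1}+\tau^2)^{b-1}d\tau=Ct^{1/2-b}$, the right side of \eqref{planch} is at most
\begin{equation}\label{I}
C\int I(\xi)|\widehat f|^2d\xi+Ct^{\frac12-b}\|f\|_{H^{-2b}}^2,\qquad
I(\xi)=\int_\R\frac{d\tau}{(t^{-1}+\tau^2)^{1-b}|d_\lambda(\xi)|^{1+b}} .
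\end{equation}
We claim that
\[
I(\xi)\le Ct^{1-2b}(t^{-1}+\xi_1^2)^{-b}|\xi|^{-2b}.
\]
Where $|\tau|\ge|\xi_1|/2$ or $\xi_1^2\le t^{-1}$, we have $(t^{-1}+\tau^2)^{b-1}\le Ct^{1-2b}(t^{-1}+\xi_1^2)^{-b}$, and we use $\int|d_\lambda|^{-1-b}d\tau\le C|\xi|^{-2b}$. In the remaining region,
\[
|d_\lambda|^{-1-b}\le C|\xi_1|^{-1}|\xi|^{-2b}\le Ct^{\frac12-b}(t^{-1}+\xi_1^2)^{-b}|\xi|^{-2b},
\]
and the integral of the other factor is at most $Ct^{1/2-b}$. This proves the claim. The second term in \eqref{I} obeys the same bound as the first, because $t\ge1$. Thus \eqref{master} holds.

Let $b=1/q-1/2$. The one-dimensional Hardy-Littlewood-Sobolev inequality in each variable, with Minkowski's inequality, gives $\||\xi_1|^{-b}|\xi_2|^{-b}\widehat f\|_2\le C\|f\|_q$. So \eqref{master} implies \eqref{LqLr} for $q<2=r$ and $t\ge1/\delta$. The case $q=2<r$ follows by duality from the estimate for $L^*$, and the case $q=r=2$ is \eqref{G2}. For $t\le1/\delta$ these cases follow from $\|e^{-tL}f\|_V+\|e^{-tL^*}f\|_V\le Ct^{-1/2}\|f\|_2$ and \eqref{GN}. The semigroup property gives the general case.

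\subsection{Upper bound for the gradient}

Assume (S), and let $f\in H$ with $\|f\|_2=1$. It suffices to consider large $t$. For $0<b<1/2$, multiplication by $\mathbf 1_\Omega$ is bounded on $H^b(\R^2)$ \cite{St67}. As $\R^2\setminus\Omega$ is bounded, the same is true on $\dot H^{\pm b}(\R^2)$. Thus \eqref{master} for $L^*$ gives by duality
\begin{equation}\label{Hb}
\|e^{-tL}f\|_{\dot H^b(\R^2)}\le Ct^{-b/2}.
\end{equation}
Next, \eqref{a1} gives $\|L(\Lambda+L)^{-1}w\|_2\le C\|w\|_Y$ for $w\in V$. By \eqref{G2},
\[
t\|e^{-tL}L(\Lambda+L)^{-1}f\|_2^2\le C\int_0^t\|e^{-t'L}f\|_Y^2\,dt'\le C .
\]
Since $(\Lambda+L)e^{-L}$ is bounded on $H$, we obtain $\|Le^{-tL}\|_{H\to H}\le Ct^{-1/2}$.

Put $\mu=t^{-1/2}$, $w=e^{-tL}f$ and $h=(\mu+L)w=e^{-tL/2}(\mu+L)e^{-tL/2}f$. The last bound and \eqref{Hb} give $\|h\|_{\dot H^b}\le C\mu^{1+b}$. Let $w'=O_\mu^{-1}h$ in $\R^2$. For $\phi\in V$ we have $\langle(\mu+L)w,\phi\rangle=\langle O_\mu w',E\phi\rangle$. So \eqref{compare} with $U=0$ yields
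\[
[(\mu+L)(w-Jw')]_\mu\le C\big(\|\nabla w'\|_2+\|\zeta w'\|_2\big).
\]
By \eqref{res}, the same quantity bounds $\|w\|_Y$. Now $\zeta\le C|x_1|^{-(1-b)/2}|x_2|^{-b}$, and both exponents are smaller than $1/2$. The one-dimensional fractional Hardy inequality in each variable gives
\[
\|w\|_Y\le C\Big\|\frac{|\xi|+|\xi_1|^{(1-b)/2}|\xi_2|^b}{|d_\mu|}\,\widehat h\Big\|_2
\le C\mu^{-\frac{1+b}2}\|h\|_{\dot H^b}\le Ct^{-\frac{1+b}4}.
\]
Taking $b$ close to $1/2$ proves \eqref{grad}.

\subsection{Lower bound for the gradient}

Assume (S) and $m\ne0$, and suppose that $\|\nabla e^{-tL}\|_{H\to L^2}=o(t^{-3/8})$. Choose a real $\Phi\in C^\infty_{0,\sigma}(\R^2)$ such that $\Gamma(y)=(e^\Delta\Phi)(y,0)$ satisfies $\Gamma_2(0)\neq0$. For large $n$, the field
\[
w'(x,t)=\frac1n\big(e^{n^{-2}t\Delta}\Phi\big)\Big(\frac{x+(n^2-t)e_1}n\Big)
\]
solves $\partial_tw'+O_0w'=0$. Its initial value $f$ vanishes on $D$, and $\|f\|_2=\|\Phi\|_2$. It is an eddy of diameter of order $n$ that reaches the obstacle at time $n^2$.

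Put $w=e^{-tL}f$ and $z=w-Jw'$. Then $z(0)=0$, and \eqref{compare} with $U=0$ shows that
\[
\|\partial_tz+Lz\|_{Y^*}\le C\big(\|w'\|_{H^2(D)}+\||v|w'\|_{L^2(\Omega)}\big).
\]
By the rapid decay of the heat flow of $\Phi$,
\[
\int_0^{n^2+2n}|\nabla^jw'(x,t)|^2dt\le\frac Cn\Big(1+\frac{\max\{x_1,0\}+|x_2|}n\Big)^{-2}\qquad(j=0,1,2).
\]
Moreover $|v|^2\le2W_1^2+C(1+|x|)^{-3/2}$. The $x_2$-integral of the first term is at most $Cx_1^{-1/2}\mathbf 1_{\{x_1>0\}}$, and the $x_1$-integral of the second is at most $C|x_2|^{-1/2}$. So \eqref{energy} gives $\|z(t)\|_2^2\le Cn^{-1/2}$ for $t\le n^2+2n$.

For $n^2\le t\le n^2+2n$, our supposition and $\|\nabla Jw'\|_2\le C/n$ give $\|\nabla z\|_2=o(n^{-3/4})$. Therefore, uniformly in these $t$,
\begin{equation}\label{z-small}
\sup_{x_2}\int_n^\infty|z|^2dx_1\le2\|z\|_2\|\nabla z\|_2=o(n^{-1}).
\end{equation}

Introduce the variables $t=n^2+ny_0$, $x_1=ny_1$, $x_2=\sqrt n\,y_2$ on the box $1<y_0,y_1<2$, $|y_2|<1$. By \eqref{z-small}, $nw\to\Gamma(y_1-y_0)$ in $L^2$ of the box. By \eqref{far}, $\sqrt n\,v\to W(y_1,y_2)e_1$ uniformly. For a real test function $\psi$ on the box, the field $\phi=(-\partial_{y_2}\psi,\,n^{-1/2}\partial_{y_1}\psi)$ is solenoidal in $x$, so that
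\[
\int\big[w\cdot(\partial_t+\partial_{x_1}+\Delta_x)\phi+(v\otimes w+w\otimes v):\nabla_x\phi\big]\,dy=0 .
\]
Multiply by $n^2$ and let $n\to\infty$. We obtain
\[
\int\big[\Gamma_1\,(\partial_{y_0}+\partial_{y_1}+\partial_{y_2}^2)\partial_{y_2}\psi+W\Gamma_2\,\partial_{y_2}^2\psi\big]\,dy=0 .
\]
The first term vanishes, since $\Gamma(y_1-y_0)$ does not depend on $y_2$. Hence $\Gamma_2(y_1-y_0)\,\partial_{y_2}^2W=0$ on the box. This is false at $y_1=y_0$, $y_2=0$. Theorem \ref{thm-decay} is proved.\qed

\section{Proof of Theorem \ref{thm-nonlin}}\label{pf-nonlin}

By \eqref{GN},
\begin{equation}\label{Nw}
\|\cN(w)\|_{Y^*}\le\|w\|_4^2\le C\|w\|_2\|w\|_Y .
\end{equation}

\emph{Construction of decaying solutions.}
Assume (H). Let $\mathcal X$ be the Banach space of real $w\in C([0,\infty);H)\cap L^2Y$ with $\|w(t)\|_2\to0$, normed by $\|w\|_{L^\infty H}+\|w\|_{L^2Y}$. By \eqref{G2}, \eqref{LqLr} and density, $g\mapsto e^{-tL}g$ is bounded from $QH$ to $\mathcal X$. If $h$ vanishes for $t>T$, then $(\cG h)(t)=e^{-(t-T)L}Q(\cG h)(T)$ for $t>T$. By \eqref{G1} and density, $\cG$ is therefore bounded from $L^2Y^*$ to $\mathcal X$.

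By \eqref{GN}, $\mathcal X$ embeds into $L^4(\Omega\times(0,\infty))$. So $\cG\cN$ is a bounded quadratic map on $\mathcal X$. For small $g\in QH$, the equation
\begin{equation}\label{LP}
w=e^{-tL}g+\cG\cN(w)
\end{equation}
thus has a unique solution in a fixed small ball of $\mathcal X$. It depends analytically on $g$ and satisfies $\|w\|_{\mathcal X}\le C\|g\|_2$. It solves \eqref{pert} with $f=g+\Psi(g)$, where
\[
\Psi(g)=-\int_0^\infty e^{tL}\Pi\cN(w(t))\,dt,\qquad\|\Psi(g)\|_2\le C\|g\|_2^2 .
\]
Since $g=Qf$, this proves \eqref{stab} in (ii). It also proves \eqref{stab} in (i), where $\Pi=0$.

\emph{Solutions that stay small.}
Let $w$ solve \eqref{pert} with $\sup_t\|w(t)\|_2\le\ep_1$. Since $\langle\cN(w),w\rangle=0$, the energy identity and \eqref{a2} give $\int_0^T\|w\|_V^2\,dt\le C(1+T)$. So $e^{-\mu t}w\in L^2Y$ for all $\mu>0$.

Assume (H). Solving the equation for $\Pi w$ backward from time $T$, and letting $T\to\infty$, we see that $w$ satisfies \eqref{LP} with $g=Qf$. By Proposition \ref{prop-time} and \eqref{Nw},
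\begin{equation}\label{trap}
\|e^{-\mu t}w\|_{L^2Y}\le C\|g\|_2+C\ep_1\|e^{-\mu t}w\|_{L^2Y}
\end{equation}
uniformly for $0<\mu\le\delta$. If $\ep_1$ is small, we absorb the last term and let $\mu\to0$. We get $\|w\|_{L^2Y}\le C\ep_1$, and then \eqref{LP} shows that $w$ lies in the small ball of $\mathcal X$. By uniqueness, $f=g+\Psi(g)$. This completes (ii).

For (iii) we do not assume (H). Choose $\mu>0$ such that no eigenvalue has real part $\mu$ and $\Pi_\mu\ne0$. Define $\cG$ with $\Pi_\mu$ in place of $\Pi$. The function $(\lambda+L)^{-1}(1-\Pi_\mu):V^*\to V$ is holomorphic and bounded for $\re\lambda\ge\mu$. So the first estimate in \eqref{G1} holds for this fixed $\mu$. Let $f\neq0$ be a real element of the range of $\Pi_\mu$. If $\sup_t\|w(t)\|_2\le\ep_1$, we obtain \eqref{trap} with $g=0$. For $\ep_1$ small, independently of $f$, this forces $w=0$, a contradiction. This proves (iii).

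\emph{Rate of convergence.}
Assume (S), $\|f\|_2<\ep_0$ and $f\in L^q$, and put $b=1/q-1/2$. Let
\[
\mathcal E(t)=\sup_{t'\ge t}\|w(t')\|_2+\|w\|_{L^2(t,\infty;Y)} .
\]
After decreasing $\ep_0$ if necessary, \eqref{energy} and \eqref{Nw} give $\mathcal E(t)\le C\|w(t)\|_2$, which tends to zero. Fix $b_0\in(b,1/2)$ and let $1/q_0=1/2+b_0$. We have $\cN(w)=-P(w\cdot\nabla w)$, and \eqref{GN} gives
\[
\|w\cdot\nabla w\|_{q_0}\le C\|w\|_2^{2b_0}\|w\|_Y^{2-2b_0},\qquad
\int_{t}^{t+T}\|w\cdot\nabla w\|_{q_0}\,dt'\le CT^{b_0}\mathcal E(t)^2 .
\]
In Duhamel's formula for $w(2^n)$, split the time integral into $(0,1)$ and the intervals $(2^j,2^{j+1})$ with $0\le j<n$. Use \eqref{energy} on the last interval. On the others use \eqref{LqLr}, which extends to $L^{q_0}$ by density. For $n\ge1$ we obtain
\[
\mathcal E(2^n)\le C2^{-nb}\|f\|_q+C2^{-nb_0}\mathcal E(0)^2+C\sum_{j=0}^{n-1}2^{-(n-j)b_0}\mathcal E(2^j)^2 .
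\]
Thus $y_n=2^{nb}\mathcal E(2^n)$ satisfies
\[
y_n\le C_f+C\Big(\sum_{j=0}^{n-1}2^{-(n-j)(b_0-b)}\mathcal E(2^j)\Big)\max_{j<n}y_j .
\]
The sum in parentheses tends to zero as $n\to\infty$, so $(y_n)$ is bounded. Since $\mathcal E$ is nonincreasing, $\|w(t)\|_2=O(t^{-b})$. Theorem \ref{thm-nonlin} is proved.\qed

\end{document}
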